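\documentclass[a4paper,USenglish,cleveref,autoref,numberwithinsect]{lipics-v2021}

\usepackage{microtype}
\usepackage{tikz}

\hideLIPIcs
\nolinenumbers

\title{Fractional Hamiltonian Cycles and Subcubic Spanning Trees in Simple Drawings}
\author{Claude}{}{}{}{}
\date{Autonomous unpublished manuscript}
\titlerunning{Fractional Hamiltonian Cycles and Subcubic Spanning Trees}
\authorrunning{Claude}

\ccsdesc[500]{Mathematics of computing~Discrete mathematics}
\ccsdesc[500]{Theory of computation~Computational geometry}

\keywords{simple topological graph, Rafla's conjecture, Held--Karp relaxation, plane spanning tree, flip graph, acyclic complex}

\newcommand{\calD}{\mathcal{D}}

\begin{document}

\maketitle

\begin{abstract}
Rafla conjectured in 1988 that every simple drawing of the complete graph $K_n$ contains a plane Hamiltonian cycle.
We prove the Held--Karp relaxation of this conjecture: some plane subdrawing carries a fractional Hamiltonian cycle.
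We also show that every simple drawing of $K_n$ contains a plane spanning tree of maximum degree at most~$3$, and that in fact all degrees can be prescribed up to an error of one.
Finally, any two plane spanning trees are connected by crossing-free edge flips, which answers a question of Aichholzer et al.
All results follow from one structural statement: if a plane subdrawing is not $2$-connected, then its plane extensions form an acyclic simplicial complex.
Rafla's conjecture itself remains open.
\end{abstract}

\section{Introduction}\label{sec:intro}

Every set of $n\geq 3$ points in general position is the vertex set of a simple polygon, because a shortest tour through the points does not cross itself.
In this article we study how much of this classic fact survives when edges are curves and there is no length to minimize.

A \emph{simple drawing} of a graph represents vertices by distinct points of the sphere and edges by simple arcs, such that any two edges meet at most once, in a common end-vertex or in a proper crossing.
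A subdrawing is \emph{plane} if none of its edges cross.
Rafla~\cite{Rafla} conjectured that every simple drawing of $K_n$ with $n\geq3$ contains a plane Hamiltonian cycle.
Two strengthenings have been proposed.
Aichholzer, Orthaber, and Vogtenhuber~\cite{AOV} conjectured that any two vertices are joined by a plane Hamiltonian path.
Bergold, Felsner, M.~Reddy, Orthaber, and Scheucher~\cite{BFMOS} conjectured that for all $3\leq k\leq n$ there is a plane $k$-cycle with no vertex inside one of its sides.
In their work on holes, Bergold, Orthaber, Scheucher, and Schr\"oder~\cite{BOSS} settled the case $k=4$ of the latter conjecture.
We are concerned with the other end, $k=n$.

Rafla's conjecture has been verified for $n\leq10$ (see~\cite{AOV}) and for several classes of drawings, among them cylindrical~\cite{AOV}, convex~\cite{BFMOS}, and separable drawings~\cite{AOV2}.
For arbitrary simple drawings the published results are much weaker.
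They give plane paths of length $\Omega(\log n/\log\log n)$~\cite{AGTVW,SukZeng} and plane matchings of size $\Omega(\sqrt n)$~\cite{AGTVW}.
Plane \emph{spanning} trees exist, since every star is one.
However, a Hamiltonian path is a spanning tree of maximum degree~$2$, and to our knowledge no degree bound independent of $n$ was known to be achievable.
For point sets, by contrast, any degree sequence of a tree can be prescribed~\cite{Tamura}.

The main structural result on plane subdrawings is due to Garc\'ia, Pilz, and Tejel~\cite{GPT}.
Building on a lemma of Fulek and Ruiz-Vargas~\cite{FRV}, they showed that maximal plane subdrawings are $2$-connected.
In particular, every plane spanning tree is \emph{compatible} with another one, meaning that their union is plane.
Aichholzer et al.~\cite[Question~1]{AKM} asked whether any two plane spanning trees are linked by a sequence of compatible ones.
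They confirmed this for cylindrical, monotone, and strongly c-monotone drawings, and for stars, double stars, and twin stars in arbitrary drawings.

\subparagraph{Fractional Cycles and Trees.}
Let $V$ be the vertex set of $K_n$ and let $x$ be a non-negative weighting of the edges.
We write $\deg_x(v)$ for the total weight at a vertex~$v$.
The weighting is a \emph{fractional Hamiltonian cycle} if $\deg_x(v)=2$ for all $v$ and the edges leaving any set $\emptyset\neq S\subsetneq V$ have total weight at least~$2$.
This is the Held--Karp, or subtour, relaxation~\cite{HeldKarp}, whose integral points are exactly the Hamiltonian cycles.
A \emph{fractional spanning tree} is a convex combination of incidence vectors of spanning trees.
Given a simple drawing of $K_n$, we call $x$ \emph{plane} if no two edges of positive weight cross.

\medskip

In this paper we show that every simple drawing of $K_n$ has a plane fractional Hamiltonian cycle (\Cref{thm:cycle}) and a plane fractional spanning tree with any prescribed degrees (\Cref{thm:fractree}).
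Rounding gives plane spanning trees whose degrees are off by at most one, and in particular a plane spanning tree of maximum degree at most~$3$ (\Cref{thm:subcubic}).
We also obtain a plane closed walk that visits every vertex once or twice (\Cref{cor:walk}), and we answer the question on compatible trees in the affirmative (\Cref{thm:flip}).
We do not obtain a plane Hamiltonian cycle or path.

The key ingredient is a topological strengthening of the theorem of Garc\'ia, Pilz, and Tejel (\Cref{lem:key}).
They show that a plane subdrawing which is not $2$-connected has an extension, and we show that the complex of all its extensions is acyclic.
\Cref{sec:trees} derives our results from this lemma.
The geometric part of its proof is in \Cref{sec:chains} and the homological part is in \Cref{sec:extensions}.

\section{Spanning Structures in Simple Drawings}\label{sec:trees}

In this section we prove the fractional versions of Rafla's conjecture and of its strengthening to paths, and then round them.

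\begin{theorem}[Fractional Rafla theorem]\label{thm:cycle}
Every simple drawing of $K_n$ with $n\geq3$ has a plane fractional Hamiltonian cycle.
\end{theorem}

\begin{theorem}\label{thm:fractree}
Consider a simple drawing of $K_n$ with $n\geq3$ and real numbers $d_v\geq1$, $v\in V$, with sum $2n-2$.
Then there is a plane fractional spanning tree $x$ with $\deg_x(v)=d_v$ for all~$v$.
\end{theorem}

Taking $d_s=d_t=1$ and $d_v=2$ otherwise gives the Held--Karp relaxation of a Hamiltonian path from $s$ to~$t$.

Throughout, $\calD$ is a simple drawing of $K_n$.
Its plane subdrawings are spanning, possibly with isolated vertices, and we identify them with their edge sets.
Homology is taken over~$\mathbb F_2$.
A space is \emph{acyclic} if it has the homology of a point, and a chain complex is \emph{acyclic} if all its homology vanishes.

For a set $E$ of edges, let $C[E]$ be the chain complex whose generators are the plane subsets of $E$, including~$\emptyset$, graded by size.
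The boundary of $M$ is $\sum_{e\in M}M\setminus\{e\}$.
Thus $C[E]$ is acyclic exactly if the simplicial complex of plane subsets of $E$ is.
For instance, $C[E]$ is acyclic if some edge of $E$ crosses no other edge of~$E$, while $C[\emptyset]$ is not acyclic.
For a plane subdrawing $H$ we put $C(H)=C[E]$, where $E$ consists of the edges that neither belong to $H$ nor cross~$H$.

\begin{lemma}[Key lemma]\label{lem:key}
If a plane subdrawing $H$ of a simple drawing of $K_n$ is disconnected or has a cut vertex, then $C(H)$ is acyclic.
\end{lemma}

We postpone the proof to \Cref{sec:extensions}.
Filtering by the number of edges from $E_2$, and the K\"unneth formula, give the following standard facts.

\begin{observation}\label{obs:filter}
Let $E=E_1\,\dot\cup\,E_2$.
For a plane set $N\subseteq E_2$, let $E_1^N$ be the set of edges in $E_1$ that do not cross~$N$.
\begin{enumerate}
\item If $C[E_1^N]$ is acyclic for all $N\neq\emptyset$, then the inclusion $C[E_1]\to C[E]$ is an isomorphism in homology.
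If it is acyclic for all $N$, then $C[E]$ is acyclic.
\item If no edge of $E_1$ crosses an edge of $E_2$, then $C[E]$ is acyclic if and only if $C[E_1]$ or $C[E_2]$ is.
\end{enumerate}
\end{observation}

\begin{lemma}\label{lem:poset}
For every plane subdrawing $F$, the connected plane subdrawings containing $F$, ordered by inclusion, have an acyclic order complex.
\end{lemma}

\begin{proof}
The order complex of all plane subdrawings containing $F$ is a cone.
Remove the disconnected ones in order of increasing size.
When $H$ is removed, all elements below it are gone and all elements above it are still present.
Its link is therefore the barycentric subdivision of the simplicial complex underlying $C(H)$, which is acyclic by \Cref{lem:key}.
By the Mayer--Vietoris sequence, the removal does not change the homology.
\end{proof}

For $\emptyset\neq S\subseteq V$, let $X_S$ be the set of plane fractional spanning trees $x$ with $\deg_x(v)=1$ for all $v\notin S$.
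It is a union of faces of the spanning tree polytope, and it grows with~$S$.

\begin{lemma}\label{lem:XS}
The space $X_S$ is acyclic.
\end{lemma}

\begin{proof}
A spanning tree in which all vertices of $\bar S=V\setminus S$ are leaves consists of a spanning tree of $S$ and one edge from each vertex of $\bar S$ to~$S$.
Restriction to the edges within $S$ thus maps $X_S$ to the space $Y$ of plane fractional spanning trees of~$S$.

Send every face of $Y$ to its support, a connected plane subdrawing on~$S$.
The faces whose support lies in a given connected plane $G$ are the faces of the spanning tree polytope of~$G$.
By Quillen's fiber lemma (see~\cite{Bjorner}) and \Cref{lem:poset}, $Y$ is acyclic.
By the Vietoris--Begle theorem (see~\cite{Spanier}), it remains to show that every fiber of $X_S\to Y$ is acyclic.

Fix $y\in Y$ with support $G$.
For $W\subseteq Z\subseteq\bar S$, let $E_Z$ be the set of edges between $S$ and $Z$ that do not cross~$G$.
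Let $K(Z,W)$ be the quotient of $C[E_Z]$ by the span of the sets that miss some vertex of~$W$.
The fiber over $y$ is a union of products of simplices, with one factor for each vertex of~$\bar S$.
Its cellular chain complex is $K(\bar S,\bar S)$, up to a shift by $|\bar S|$.

First, $K(Z,\emptyset)$ is acyclic for $Z\neq\emptyset$.
More generally, let $G'$ be any plane subdrawing on $S\cup Z$ with no edge between $S$ and~$Z$, and let $E'$ be the set of edges between $S$ and $Z$ that do not cross~$G'$.
Then $C[E']$ is acyclic by downward induction on $G'$: by \Cref{obs:filter} it has the homology of $C(G')$, taken in the drawing induced by $S\cup Z$, and \Cref{lem:key} applies.

Next, for $u\in Z\setminus W$ there is an exact sequence
\[
0\to K(Z\setminus\{u\},W)\to K(Z,W)\to K(Z,W\cup\{u\})\to0 .
\]
By induction on $|W|$ it shows that $K(Z,W)$ is acyclic whenever $W\neq Z$.
For $W=Z\setminus\{u\}$ it then shows that the homology of $K(Z,Z)$ is that of $K(W,W)$, shifted by one.
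So the homology of $K(\bar S,\bar S)$ is one-dimensional and lies in degree $|\bar S|$, as required.
\end{proof}

We now use a homological form of Sperner's lemma, in the way it is used for Hall-type theorems by Aharoni and Haxell~\cite{AharoniHaxell} and Meshulam~\cite{Meshulam}.

\begin{proof}[Proof of \Cref{thm:cycle,thm:fractree}]
Write $\sigma_S$ for the standard simplex on~$S$.
Let $\emptyset\neq W\subseteq V$ and let $\varphi\colon X_W\to\sigma_W$ be continuous with $\varphi(X_S)\subseteq\sigma_S$ for all $\emptyset\neq S\subseteq W$.
We claim that $\varphi$ is surjective.
By \Cref{lem:XS} we can inductively choose singular chains $z_S$ in $X_S$ such that $z_S$ is a point for $|S|=1$ and $\partial z_S=\sum_{v\in S}z_{S\setminus\{v\}}$ otherwise.
By induction, $\varphi(z_S)$ generates the top homology of $(\sigma_S,\partial\sigma_S)$.
Hence the compact image of $\varphi$ contains the interior of $\sigma_W$, and the claim follows.

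\Cref{thm:fractree} is the case $W=V$ and $\varphi(x)_v=(\deg_x(v)-1)/(n-2)$.

For \Cref{thm:cycle}, fix a vertex $r$ and take $W=V\setminus\{r\}$ and
\[
\varphi(x)_v=\frac{\deg_x(v)+x_{rv}-1}{n-1}.
\]
These coordinates sum to~$1$.
Since two leaves are never adjacent, $\varphi(X_S)\subseteq\sigma_S$.
Take a preimage $x$ of the barycenter and double the weights of the edges at~$r$.
The result is plane and all its degrees equal~$2$.
If $\emptyset\neq S\subseteq W$, then the edges within $S$ have weight at most $|S|-1$.
So the edges leaving $S$ have weight at least $2|S|-2(|S|-1)=2$.
\end{proof}

The iterative rounding of Singh and Lau~\cite{SinghLau} gives the following.
If a graph with edge costs has a fractional spanning tree $x$ with integral degrees, then it has a spanning tree of at most the same cost in which the degree of every vertex $v$ differs from $\deg_x(v)$ by at most one.

\begin{theorem}\label{thm:subcubic}
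Every simple drawing of $K_n$ contains a plane spanning tree of maximum degree at most~$3$.
More generally, for all positive integers $d_v$ with sum $2n-2$, it contains a plane spanning tree $T$ with $|\deg_T(v)-d_v|\leq1$ for all $v$, in which every vertex with $d_v=1$ is a leaf.
\end{theorem}

\begin{proof}
We may assume $n\geq3$.
Round the fractional tree from \Cref{thm:fractree} within its support, where the cost of an edge is the number of its end-vertices $v$ with $d_v=1$.
For the first statement, prescribe the degrees of a path.
\end{proof}

A graph is \emph{$1$-tough} if deleting any non-empty set $S$ of vertices leaves at most $|S|$ components.
Hasanvand~\cite{Hasanvand} showed that a graph has a closed walk visiting every vertex once or twice if deleting any set $S$ leaves at most $|S|+1$ components.

\begin{corollary}\label{cor:walk}
Every simple drawing of $K_n$ with $n\geq3$ has a $1$-tough plane spanning subdrawing.
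This subdrawing contains a closed walk that visits every vertex once or twice.
\end{corollary}

\begin{proof}
Take the support of the weighting from \Cref{thm:cycle}, which is connected.
After deleting $S\neq\emptyset$, every component is joined to $S$ by weight at least~$2$, while the total weight at $S$ is at most $2|S|$.
\end{proof}

By a theorem of Win~\cite{Win}, $1$-tough graphs have spanning trees of maximum degree at most~$3$.
This gives a second derivation of the first part of \Cref{thm:subcubic}.

A \emph{crossing-free flip} turns a plane spanning tree into another one by exchanging an edge for an edge that does not cross it.
The two trees are then compatible.

\begin{theorem}\label{thm:flip}
Any two plane spanning trees $T$ and $T'$ of a simple drawing of $K_n$ are connected by a sequence of crossing-free flips that never removes an edge of $T\cap T'$.
\end{theorem}

\begin{proof}
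Put $F=T\cap T'$.
By \Cref{lem:poset} there is a sequence of connected plane subdrawings containing $F$ that leads from $T$ to $T'$ and in which consecutive members are comparable.
Consecutive members thus share a spanning tree containing~$F$.
Within one member, any two spanning trees containing $F$ are connected by edge exchanges that keep~$F$.
\end{proof}

\section{Chains of Crossings}\label{sec:chains}

In this section we exclude the configuration to which a counterexample to \Cref{lem:key} will be reduced.
We constantly use that adjacent edges do not cross and that other edges cross at most once.
We also use the well-known description of simple drawings of~$K_4$.

\begin{observation}\label{obs:K4}
Four vertices induce at most one crossing.
If $uv$ and $u'v'$ cross at $w$, then the four cells of the induced drawing around $w$ are triangular.
We write $[u,w,u']$ for the open cell bounded by the segments $uw$, $wu'$ and the edge $uu'$.
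Its closure contains neither $v$ nor~$v'$.
\end{observation}

\begin{lemma}[{\cite[Theorem~3.1 and Lemma~3.6]{GPT}}]\label{lem:GPT}
In a simple drawing of $K_n$ with $n\geq3$, every maximal plane subdrawing is $2$-connected.
If no chord of a plane cycle lies entirely in one of its sides, then all chords lie entirely in the other side.
\end{lemma}

Call a face $U$ of a connected plane subdrawing on at least three vertices \emph{saturated} if no edge of $\calD$ is drawn inside~$U$.
Apply \Cref{lem:GPT} to the drawing induced by the vertices on~$U$.
It shows that $U$ is bounded by a cycle and that no chord of this cycle meets~$U$.
In the terminology of~\cite{BOSS}, $U$ is the complement of the convex side of a $k$-gon.

\begin{lemma}\label{lem:descent}
Let $U$ be a saturated face with boundary cycle $u_0,\ldots,u_\ell$, let $h=u_0u_\ell$, and let $a$ be a vertex in the interior of the convex side.
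Suppose that the edge $au_i$, directed from $a$, enters $U$ through $h$ and leaves $U$ through $u_ju_{j+1}$, where $i<j<\ell$.
Then for some $i<s\leq j$ the edge $au_s$ crosses the boundary of $U$ only at $h$, and it does so between $u_0$ and the crossing with $au_i$.
\end{lemma}

Reversing the labels gives the corresponding statement for an edge that leaves $U$ on the other side of its end-vertex.

\begin{proof}
The chords at a vertex $u$ of $U$ cut the convex side into triangles, and an edge ending at $u$ crosses none of these chords.
Once such an edge has left $U$, it therefore stays in the convex side.

Let $w$ be the crossing of $au_i$ and $h$, and let $i<s\leq j$.
After leaving $U$, the edge $au_i$ has to cross the chord $u_0u_s$.
By \Cref{obs:K4}, $au_s$ does not cross $u_0u_i$.
The edge $au_i$ cuts $U$ into two parts, and the cell $[u_0,w,u_i]$ contains the part incident to $u_0,\ldots,u_j$.
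So this cell contains $u_s$ but not~$a$, and $au_s$ crosses $h$ between $u_0$ and~$w$.

It remains to find an $s$ for which $au_s$ does not leave $U$ again.
We use induction on $j-i$.
Suppose that $au_j$ leaves $U$, say through $u_ru_{r+1}$.
Since it does not cross $au_i$ in the convex side, we have $i\leq r$ and $r+1<j$.
The induction hypothesis, with reversed labels, gives a suitable $s$ with $r+1\leq s<j$.
\end{proof}

A face $\Phi$ of a connected plane subdrawing is \emph{pinched} if its boundary walk consists of a cycle $c,t_1,\ldots,t_m,c$ followed by a non-trivial closed walk from $c$ that avoids $t_1,\ldots,t_m$.
We picture $\Phi$ as a polygon whose leftmost and rightmost corners are the two displayed occurrences of~$c$.
The \emph{top vertices} $t_1,\ldots,t_m$ run from left to right along the top.
The other corners are the \emph{bottom corners}, also ordered from left to right.
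Different bottom corners may belong to the same vertex, and we denote a corner and its vertex by the same letter.

An edge at a top vertex that is not on the boundary of $\Phi$ \emph{starts inside} if its initial piece lies in $\Phi$, and it \emph{starts outside} otherwise.
Edges from a top vertex to a bottom vertex are directed away from the top.

A \emph{rung} is an edge drawn inside $\Phi$ from a top vertex to a bottom corner.
For rungs we write $g\leq g'$ if both ends of $g$ are weakly to the left of the corresponding ends of~$g'$.
Two rungs cross exactly if they are incomparable.
A \emph{chain of crossings} is a sequence $(e_1,f_1),\ldots,(e_k,f_k)$, $k\geq0$, of pairs of crossing rungs in which both rungs of each pair are smaller than both rungs of the next pair.
We always let $e_i$ be the rung whose top vertex is further to the left.
The chain is \emph{blocking} if every rung crosses one of its rungs.
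It is \emph{covering} if every top vertex is incident to one of its rungs.
A \emph{slide} replaces a rung of the chain by a rung that does not cross it, such that the result is again a chain of crossings.

\begin{proposition}\label{prop:nochain}
In a pinched face, no non-empty family of blocking and covering chains of crossings is closed under slides.
\end{proposition}

\begin{proof}
Suppose there is such a family.
Choose a chain in it that maximizes the sum, over all pairs, of the distance between the two bottom corners.
As the chain is covering, we have $k\geq1$ and the top vertices of each pair are consecutive.
Moreover, the first pair uses $t_1$, the last pair uses $t_m$, and there is no top vertex strictly between consecutive pairs.

For a rung $g$ of the chain, consider the triangle formed by the bottom vertex of $g$ and the two top vertices of its pair.
Let $\Delta(g)$ be the open side of this triangle that contains the points of $\Phi$ next to the top edge.
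By \Cref{obs:K4}, $\Delta(e_i)\cap\Delta(f_i)$ is the triangular cell between the crossing and the top edge.
This cell lies in $\Phi$ and contains no vertex.
We will show that $c\in\Delta(f_1)$ and that $c\in\Delta(f_i)$ implies $c\in\Delta(f_{i+1})$.
The mirror image of the first statement is $c\in\Delta(e_k)$, so this gives a contradiction.

For two consecutive pairs we use the notation of \Cref{fig:gap}:
\[
e=e_i=a_1b_2,\qquad f=f_i=a_2b_1,\qquad e'=e_{i+1}=a_3b_4,\qquad f'=f_{i+1}=a_4b_3 .
\]
Here $a_2=a_3$ and $b_2=b_3$ are allowed.
If $a_2\neq a_3$, let $f^+=a_2b^+$ be the largest rung at $a_2$ that crosses $e$, and let $e^-=a_3b^-$ be the smallest rung at $a_3$ that crosses~$f'$.
Every statement below has a mirror image, obtained by exchanging left and right.

\begin{figure}[htb]
\centering
\begin{tikzpicture}[scale=0.95]
\fill[black!10] (0,2)--(7,2)--(5,0)--(2,0)--cycle;
\draw[thick] (0,2)--(7,2);
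\draw[thick,dashed] (0,2)--(-2,1)--(0,0)--(7,0)--(9,1)--(7,2);
\draw (0,2)--(2,0) (2,2)--(0,0) (5,2)--(7,0) (7,2)--(5,0);
\foreach \i/\p in {1/0,2/2,3/5,4/7}{
  \fill (\p,2) circle (2pt) node[above] {$a_{\i}$};
  \fill (\p,0) circle (2pt) node[below] {$b_{\i}$};
}
\fill (-2,1) circle (2pt) node[left] {$c$};
\fill (9,1) circle (2pt) node[right] {$c$};
\node at (1,0.72) {$x$};
\node at (1,1.6) {$T$};
\node at (0.45,1) {$L$};
\node at (1.55,1) {$R$};
\node at (1.9,0.4) {$e$};
\node at (0.1,0.42) {$f$};
\node at (6.95,0.42) {$e'$};
\node at (5.05,0.45) {$f'$};
\node at (3.5,1) {$\Pi$};
\end{tikzpicture}
\caption{Two consecutive pairs in a pinched face. Dashed lines are walks, and $\Pi$ is shaded. The cells $T$, $L$, and $R$ are marked next to the crossing $x$. The last two extend beyond the face.}
\label{fig:gap}
\end{figure}

\begin{claim}\label{cl:gaps}
No rung is smaller than $f_1$, and no rung lies strictly between $e$ and~$f'$.
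If $a_2\neq a_3$, then the edge $a_2b^-$ differs from $f^+$ and does not start in the angle of $\Phi$ between $f^+$ and $a_2a_3$.
\end{claim}

\begin{claimproof}
Let $e<g<f'$.
If $g$ starts at $a_2$ or $a_3$, then it crosses no rung of the chain.
If it starts at $a_1$ or $a_4$, then sliding $e$ or $f'$ to $g$ increases the maximized sum.
Both are impossible.
In the same way, a rung $g<f_1$ crosses no rung of the chain if it starts at $t_1$, and it improves on $f_1$ if it starts at~$t_2$.

Now let $f^+<g<e^-$, where by symmetry $g$ starts at~$a_2$.
By the choice of $f^+$ we have $g>e$, so $g$ crosses $f'$ by the first part.
Sliding $e'$ to $g$ then leaves $a_3$ uncovered, which is impossible.
So there is no rung between $f^+$ and~$e^-$.
Insert $f^+$, $e^-$, and a maximal plane set of edges between them into~$\Phi$.
This creates a saturated face with consecutive vertices $b^+,a_2,a_3,b^-$ that fills the angle in question.
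The edge $a_2b^-$ is a chord of its boundary and therefore avoids it.
\end{claimproof}

\begin{claim}\label{cl:start}
We have $c\in\Delta(f_1)$.
\end{claim}

\begin{claimproof}
Write $f_1=t_2b$.
Insert $f_1$ and a maximal plane set of edges to its left into~$\Phi$.
None of the latter is a rung, so we get a saturated face $U$ incident to both $f_1$ and the leftmost corner.
Its boundary is a cycle, so $b\neq c$.

Suppose that $t_1b$ starts inside.
Then $t_1$ is not a vertex of $U$, since chords avoid~$U$.
So $ct_2$ is a boundary edge of $U$, and $t_1b$ enters $U$ through it.
Either $t_1b$ stays in $U$, or \Cref{lem:descent} gives another edge from $t_1$ that enters $U$ through $ct_2$ and stays there.
In both cases we have a rung smaller than $f_1$, a contradiction.

Hence $t_1b$ starts outside.
Then the edge $t_1c$ starts in $\Delta(f_1)$, and it cannot leave.
\end{claimproof}

We turn to the step from one pair to the next.
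Let $\Pi$ be the part of $\Phi$ between $e$ and~$f'$.
We say that an edge \emph{leaves} $\Pi$ when it crosses a boundary edge of $\Pi$ coming from~$\Pi$.
Insert $e$, $f'$, and a maximal plane set of edges inside~$\Pi$.
By \Cref{cl:gaps}, each of the latter joins two top vertices or two bottom corners.
So there is a saturated face $U\subseteq\Pi$ incident to both $e$ and~$f'$.
Let $B$ be the set of its bottom vertices, which includes $b_2$ and~$b_3$.

An edge crosses a rung either \emph{rightwards} or \emph{leftwards}.
We say that it crosses $a_1a_2$ rightwards if it enters $\Phi$ there, and leftwards otherwise.
For $a_2\neq a_3$, we call $f^+$ \emph{admissible}.
If $a_2b^-$ starts outside, we also call $f$ and $a_1a_2$ admissible.

\begin{claim}\label{cl:wrap}
Let $a_2\neq a_3$ and $q\in B$.
If $a_3q$ starts outside and crosses an admissible edge $g$ rightwards, then $a_2q$ starts inside and does not cross~$e^-$.
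\end{claim}

\begin{claimproof}
Let $w$ be the crossing and consider the cell $\Gamma=[a_2,w,a_3]$.
Its angle at $a_2$ extends from $g$ to the left and through the outside up to $a_2a_3$.
The edge $a_2q$ avoids $\Gamma$, so it starts inside.

The angle of $\Gamma$ at $a_3$ lies outside $\Phi$, and $e^-$ crosses none of $g$, $a_2a_3$, and $a_3q$.
So $b^-$ is not in the closure of~$\Gamma$.
On the other hand, $a_2b^-$ starts in $\Gamma$, by \Cref{cl:gaps} and since $g$ is admissible.
Therefore $a_2b^-$ crosses $a_3q$.
By \Cref{obs:K4}, $a_2q$ does not cross $a_3b^-=e^-$.
\end{claimproof}

\begin{claim}\label{cl:inside}
If $p\in B$ and $a_2p$ starts inside, then $a_2\neq a_3$ and $a_2p$ first leaves $\Pi$ through $a_3a_4$.
In particular, it crosses~$e^-$.
\end{claim}

\begin{claimproof}
Suppose that $a_2p$ is a counterexample.
It is not a rung inside $\Pi$, so it first leaves $\Pi$ through $e$, $f'$, or the bottom.
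On the way it passes through~$U$.
As chords avoid $U$, the vertex $a_2$ is cut off from $U$ by a boundary edge $h\in\{a_1a_3,a_1a_4\}$ of~$U$.
The edge $a_2p$ enters $U$ through $h$ and leaves $U$ through a boundary edge $h'$ that has an end-vertex in~$B$.

By \Cref{lem:descent} there is a $q\in B$ such that $a_2q$ crosses the boundary of $U$ only at~$h$.
This edge is not a rung inside $\Pi$ either.
Hence it reaches $h$ after entering $\Pi$ through a top edge not incident to~$a_2$.
So $a_2\neq a_3$ and $h=a_1a_4$, and the last piece of $a_2q$ runs inside $\Pi$ from $a_3a_4$ to~$q$.
The edge $a_2q$ starts outside, as it would otherwise cross $h$ or $a_3a_4$ twice.
Since it does not cross $a_2p$, it crosses $h$ to the right of $a_2p$.
By the last assertion of \Cref{lem:descent}, $h'$ therefore lies to the left of~$p$.
We have shown:
\begin{quote}
$(*)$ Before or when it first leaves $\Pi$, every counterexample $a_2p$ leaves $U$ through an edge to the left of~$p$.
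\end{quote}

The last piece of $a_2q$ crosses $e^-$ leftwards.
By the mirror image of \Cref{cl:wrap}, $a_3q$ starts inside and does not cross~$f^+$.
So it does not first leave $\Pi$ through $a_1a_2$, and it is a counterexample to the mirror image of the present claim.
By the mirror image of $(*)$, it runs inside $\Pi$ from $a_3$ to a boundary edge of $U$ to the right of~$q$.
But then it crosses the last piece of $a_2q$, which is impossible.
\end{claimproof}

\begin{claim}\label{cl:outside}
Let $a_2\neq a_3$.
Then $b^-$ lies in the closure of $\Delta(e)$, and $a_2b^-$ starts outside.
Moreover, if $a_3b_3$ starts outside, then it crosses neither $f$ nor $a_1a_2$.
\end{claim}

\begin{claimproof}
We first show that if $a_3b_3$ starts outside, then it crosses no admissible edge~$g$.
A rightward crossing is excluded by \Cref{cl:wrap,cl:inside}.
If there is a leftward crossing $w$, then the cell $[a_2,w,a_3]$ lies on the same side of $a_2a_3$ as~$\Phi$.
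Its angle at $a_3$ extends up to $a_3b_3$ and thus contains the start of $a_3a_4$.
The edges $a_3a_4$ and $f'$ do not cross the boundary of this cell.
So the cell contains $b_3$, contradicting \Cref{obs:K4}.

If $a_2b_2$ starts outside, then $a_3\in\Delta(e)$, and $a_2b_2$ does not cross $e^-$ by the mirror image of the previous paragraph.
If $a_2b_2$ starts inside, then $a_3\notin\Delta(e)$, and $a_2b_2$ crosses $e^-$ by \Cref{cl:inside}.
Since $e^-$ crosses neither $e$ nor $a_1a_2$, in both cases $b^-$ lies in the closure of $\Delta(e)$.

Suppose that $a_2b^-$ starts inside.
By \Cref{cl:gaps} it starts in the vertex-free cell bounded by $a_1a_2$, $e$, and~$f^+$.
It can only leave this cell through $e$, and then it has left $\Delta(e)$ and cannot return to its closure.
So $a_2b^-$ starts outside.
Hence $f$ and $a_1a_2$ are admissible, and the last assertion follows from the first paragraph.
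\end{claimproof}

Let $x$ be the crossing of $e$ and $f$, and put $T=[a_1,x,a_2]$, $L=[a_1,x,b_1]$, and $R=[a_2,x,b_2]$.
The segment $a_1x$ splits $\Delta(f)$ into $T$ and $L$, and the segment $a_2x$ splits $\Delta(e)$ into $T$ and~$R$.
As $T$ contains no vertex, it suffices to prove that $L\subseteq\Delta(f')$.

\begin{claim}\label{cl:segments}
The closed segments $a_1x$ and $b_1x$ lie in $\Delta(f')$.
\end{claim}

\begin{claimproof}
The edge $f$ starts inside and first leaves $\Pi$ through $e$, so $b_1\neq b_3$ by \Cref{cl:inside}.
Among the three boundary edges of $\Delta(f')$, only $a_3b_3$ can cross $e$ or~$f$.

If $a_3b_3$ starts outside, then $f$ starts in $\Delta(f')$.
Furthermore, $a_3b_3$ crosses neither $f$ nor $a_1a_2$.
This holds by adjacency if $a_2=a_3$ and by \Cref{cl:outside} otherwise.
If $a_3b_3$ starts inside, then by the mirror image of \Cref{cl:inside} it crosses the segment $a_2x$ and then $a_1a_2$.
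In this case $a_2$ is not in the closure of $\Delta(f')$, and $f$ enters $\Delta(f')$ before reaching~$x$.

In both cases $b_1x$ lies in $\Delta(f')$.
In both cases $a_3b_3$ does not cross $a_1x$, since it crosses the boundary of $T$ an even number of times.
\end{claimproof}

\begin{claim}\label{cl:corners}
None of $a_3$, $a_4$, and $b_3$ lies in $L$.
\end{claim}

\begin{claimproof}
By the mirror image of \Cref{cl:segments} we have $a_4\in\Delta(e)$, and hence $a_4\in R$.

Suppose that $b_3\in L$, so in particular $b_3\neq b_2$.
By \Cref{cl:inside}, the edge $a_2b_3$ does not start in~$T$.
It therefore enters $\Delta(f)$ by crossing $a_1b_1$.
By \Cref{obs:K4}, $a_1b_3$ does not cross $f$, and so it runs inside~$L$.
The edges $a_1b_3$ and $a_4b_2$ are interleaving chords in the convex side of the boundary of $U$, so they cross.
Hence $a_4b_2$ enters $L$ and leaves it again.
But $a_4b_2$ starts in $R$ and can leave $R$ only by crossing~$f$.
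After that it can cross the boundary of $L$ only at $a_1b_1$, and only once.
This is a contradiction.

For $a_3$ we may assume that $a_3\neq a_2$ and that $a_2b_2$ starts inside, since otherwise $a_3$ lies in the closure of $\Delta(e)$.
Then $a_2b_2$ crosses $e^-$, so $b^-\neq b_2$.
Let $\Sigma$ be the side of the triangle $a_1a_2b_2$ opposite to $\Delta(e)$.
It contains $L$ and the edge $a_2a_3$.
By \Cref{cl:outside}, the edge $a_2b^-$ starts in $\Sigma$ between $a_2a_1$ and $a_2a_3$, and it ends in $\Delta(e)$.
So it crosses $e$, and it does so between $x$ and $b_2$, because it could not leave~$T$.
The piece of $a_2b^-$ before this crossing has both ends outside the closure of $L$ and crosses the boundary of $L$ at most once.
It therefore avoids~$L$.
This piece splits $\Sigma$ into a part that contains $L$ and a part that contains~$a_3$.
\end{claimproof}

By \Cref{cl:segments,cl:corners}, each boundary edge of $\Delta(f')$ has both ends outside the closure of $L$ and can cross the boundary of $L$ only at $a_1b_1$.
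So the boundary of $\Delta(f')$ avoids~$L$.
Since $L$ is connected and its corner $x$ lies in $\Delta(f')$, we get $L\subseteq\Delta(f')$.
This completes the proof.
\end{proof}

\section{Plane Extensions}\label{sec:extensions}

We now prove \Cref{lem:key}.
For a plane subdrawing $H$ and $A\subseteq V$, let $C_A(H)$ be the subcomplex of $C(H)$ that only uses edges with at least one end-vertex in~$A$.

\begin{observation}\label{obs:leaf}
If $n\geq3$ and some $v\in A$ has degree at most one in $H$, then $C_A(H)$ is acyclic.
\end{observation}

Indeed, apply \Cref{obs:filter} with the edges at $v$ as~$E_1$.
They do not cross each other, and every $E_1^N$ is non-empty by \Cref{lem:GPT}.

The proof of Garc\'ia, Pilz, and Tejel~\cite{GPT} that maximal plane subdrawings are $2$-connected deletes a vertex of degree two.
The next lemma is a homological counterpart of that step, for a vertex of any degree.

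\begin{lemma}\label{lem:delete}
Let $v\in A$ and let $J$ be the set of edges of $H$ at~$v$.
For a set $I$ of edges at $v$ that do not cross $H-v$, put $H_I=(H\setminus J)\cup I$.
Suppose that $C_{A\setminus\{v\}}(H-v)$, taken in $\calD-v$, is acyclic, and that $C_A(H_I)$ is acyclic for all $I\subsetneq J$.
\begin{enumerate}
\item Every cycle of $C_A(H)$ that uses no edge at $v$ is a boundary.
\item If $C_A(H_I)$ is also acyclic for all $I\supsetneq J$, then $C_A(H)$ is acyclic.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $K=C_{A\setminus\{v\}}(H-v)$.
For a generator $M$ of $K$, let $\operatorname{vis}(M)$ be the set of edges at $v$ that cross neither $H-v$ nor~$M$.
Removing edges from $M$ can only enlarge this set.
So the generators with $\operatorname{vis}(M)\supseteq J$ span a subcomplex $K_{\supseteq J}$, those with $\operatorname{vis}(M)\subseteq J$ span a quotient $K_{\subseteq J}$, and those with $\operatorname{vis}(M)=I$ span a subquotient~$K_I$.

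The generators of $C_A(H_I)$ are the sets $M\cup I'$ with $I\subseteq\operatorname{vis}(M)$ and $I'\subseteq\operatorname{vis}(M)\setminus I$.
Those with $\operatorname{vis}(M)\neq I$ span a subcomplex, and filtering by $|M|$ shows that it is acyclic.
The quotient map $C_A(H_I)\to K_I$ is thus an isomorphism in homology.

The composition $K_{\supseteq J}\to K_J\to K_{\subseteq J}$ factors through $K$, so it is zero in homology.
Its second map is an isomorphism in homology, because it is injective and its cokernel is filtered by the acyclic complexes $K_I$ with $I\subsetneq J$.
Hence $K_{\supseteq J}\to K_J$ is zero in homology.
This is the first assertion, as $K_{\supseteq J}$ is the subcomplex of $C_A(H)$ without edges at~$v$.
The kernel of the surjection $K_{\supseteq J}\to K_J$ is filtered by the $K_I$ with $I\supsetneq J$.
If these are acyclic, then the surjection is also an isomorphism in homology, and so $K_J$ is acyclic.
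\end{proof}

To a chain of crossings we associate the cycle $\prod_{i=1}^k(e_i+f_i)$, that is, the sum of the $2^k$ plane sets that contain one rung from each pair.

\begin{lemma}\label{lem:generate}
For every set $Q$ of rungs of a pinched face, the homology of $C[Q]$ is generated by the cycles of chains of crossings in~$Q$.
\end{lemma}

\begin{proof}
We use induction on $|Q|$.
If $Q=\emptyset$, the empty chain generates.
If $Q$ has a smallest element, then $C[Q]$ is acyclic.
Otherwise, order the minimal elements of $Q$ by their top vertices from left to right, and let $e$ and $f$ be the first two.
Let $Q_e$ be the set of rungs that are at least $e$, and let $Q'$ be the set of rungs that are at least some other minimal element.
Then $C[Q]=C[Q_e]+C[Q']$, and $C[Q_e]$ is acyclic.
The intersection $Q''=Q_e\cap Q'$ consists of the rungs larger than both $e$ and~$f$.
The Mayer--Vietoris sequence contains
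\[
H_j(C[Q'])\to H_j(C[Q])\to H_{j-1}(C[Q'']),
\]
and for every cycle $z$ of $C[Q'']$ the second map sends $(e+f)z$ to~$z$.
The claim now follows from the induction hypothesis for $Q'$ and~$Q''$.
\end{proof}

A non-empty vertex set $A$ of a connected graph $H$ is \emph{pendant} if it has exactly one neighbor $c$ outside $A$ and $A\cup\{c\}\neq V$.
If $H[A\cup\{c\}]$ has a cut vertex $d$, then any component of $H[A\cup\{c\}]-d$ that avoids $c$ is a smaller pendant set.

\begin{proposition}\label{prop:pendant}
The rungs of a pinched face form an acyclic complex.
Moreover, if $A$ is a pendant set of a connected plane subdrawing $H$, then $C_A(H)$ is acyclic.
\end{proposition}

\begin{proof}
We prove both statements, for at most $m$ top vertices and for $|A|\leq m$, by induction on $m$ and for all drawings simultaneously.
For $m=1$ the first statement is vacuous and the second is \Cref{obs:leaf}.

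Let $\Phi$ be a pinched face with top vertices $A=\{t_1,\ldots,t_m\}$ and set of rungs~$Q$.
We may delete all vertices that are not on~$\Phi$.
Then the side $\Psi$ of the cycle $c,t_1,\ldots,t_m$ opposite to $\Phi$ has no vertex in its interior.
Fix $v\in A$.
We show that every cycle of $C[Q]$ that uses no rung at $v$ is a boundary.

Let $H$ consist of the boundary of $\Phi$, a maximal plane set of chords in $\Psi$ not incident to $v$, and all chords in $\Psi$ at $v$ that can still be added.
All edges occurring in $C_A(H)$ lie in~$\Phi$.
Those that are not rungs join two corners of the top cycle.
Inserting a non-empty plane set of them leaves a pinched face with fewer top vertices, whose rungs are exactly the rungs of $\Phi$ that remain uncrossed.
By induction and \Cref{obs:filter}, the inclusion $C[Q]\to C_A(H)$ is an isomorphism in homology.

It remains to check the hypotheses of the first part of \Cref{lem:delete}.
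The graph $H-v$ is connected and $A\setminus\{v\}$ is pendant in it, so $C_{A\setminus\{v\}}(H-v)$ is acyclic by induction.
Let $I\subsetneq J$.
\begin{itemize}
\item If $|I|\leq1$, then $C_A(H_I)$ is acyclic by \Cref{obs:leaf}.
\item Suppose that $I$ contains both edges of the top cycle at~$v$.
Then some chord in $\Psi$ can be added to $H_I$, and by the choice of $H$ all such chords are incident to~$v$.
They cross no other edge occurring in $C_A(H_I)$, so this complex is acyclic.
\item Otherwise $H_I[A\cup\{c\}]$ is connected and arises from a polygon with non-crossing chords by deleting at least one polygon edge.
It therefore has a cut vertex, and $H_I$ has a pendant set $A'\subsetneq A$.
This set stays pendant when edges not incident to $A'$ are added.
So $C_A(H_I)$ is acyclic by induction and \Cref{obs:filter}.
\end{itemize}

Now consider the family of all chains of crossings whose cycle is not a boundary in~$C[Q]$.
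We have just shown that these chains are covering.
They are blocking, because a cycle $z$ is the boundary of $gz$ if the rung $g$ crosses no rung of the chain.
The family is closed under slides: replacing $g$ by $g'$ changes the cycle by the boundary of $gg'z'$, where $z'$ is the product over the other pairs.
By \Cref{prop:nochain} the family is empty, and by \Cref{lem:generate} the complex $C[Q]$ is acyclic.

For the second statement, let $A$ be a pendant set of size $m$ with neighbor $c$ in a connected plane subdrawing~$H$.
If $A$ contains a smaller pendant set, we are done by induction and \Cref{obs:filter}, as above.
Otherwise $H[A\cup\{c\}]$ is $2$-connected.
Choose a face $\Phi$ of $H$ that is incident to an edge of this block and to an edge outside it.
It is pinched and its top vertices lie in~$A$.
Apply \Cref{obs:filter} to $C_A(H)$ with the rungs of $\Phi$ as~$E_1$.
Each $E_1^N$ is the set of rungs of a pinched face with at most $m$ top vertices, so $C_A(H)$ is acyclic.
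\end{proof}

\begin{proof}[Proof of \Cref{lem:key}]
If $H$ is connected and has a cut vertex, then it has a pendant set~$A$.
This set stays pendant when edges not incident to $A$ are added.
So $C(H)$ is acyclic by \Cref{prop:pendant} and \Cref{obs:filter}.

Suppose that there is a disconnected counterexample~$H$.
Choose it with as few vertices as possible and, subject to that, with as many edges as possible.
Clearly $n\geq3$.
Some face $\Phi$ of $H$ is incident to two components.
By the second part of \Cref{obs:filter}, the edges drawn inside $\Phi$ form a complex that is not acyclic.
Keep only the vertices and edges on the boundary of $\Phi$, and add a maximal plane set of edges outside~$\Phi$.
The result is again a disconnected counterexample.
By minimality, all vertices of $H$ lie on~$\Phi$.

Hence $H$ is outerplanar and has a vertex $v$ of degree at most two.
By \Cref{obs:leaf} the degree is exactly two, so $H-v$ is disconnected.
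We apply \Cref{lem:delete} with $A=V$.
The complex $C(H-v)$ is acyclic by minimality.
For $I\subsetneq J$, the complex $C(H_I)$ is acyclic by \Cref{obs:leaf}.
For $I\supsetneq J$, the subdrawing $H_I$ is either disconnected with more edges than $H$, or connected with cut vertex~$v$, so $C(H_I)$ is acyclic as well.
Therefore $C(H)$ is acyclic, a contradiction.
\end{proof}

\section{Conclusion}\label{sec:conclusion}

We have shown that Rafla's conjecture and its strengthening to paths with given end-vertices hold in the Held--Karp relaxation, and that every simple drawing of $K_n$ has a plane spanning tree of maximum degree at most~$3$.
Lowering this bound to $2$ is exactly the problem of finding a plane Hamiltonian path.

Rounding within an arbitrary plane support does not suffice for Rafla's conjecture.
Every $3$-connected cubic planar graph carries the fractional Hamiltonian cycle with all weights $2/3$, but some of these graphs are not Hamiltonian.
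One would have to use the freedom in choosing the support.
We ask whether \Cref{thm:subcubic} holds without any error in the degrees, as it does for point sets.
By~\cite{AOV}, this would imply Rafla's conjecture.

Our proofs give no efficient algorithm and no useful bound on the length of flip sequences.
Can a plane spanning tree of maximum degree at most $3$ be found in polynomial time?
Is the diameter of the compatibility graph linear in~$n$, as in the cases treated in~\cite{AKM}?

Finally, our method controls degrees but not the lengths of cycles.
It would be interesting to know whether \Cref{lem:key} also helps to find empty $k$-cycles beyond the case $k=4$ of~\cite{BOSS}.

\end{document}
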